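\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\title{Non-isentropic fluids under weak stochastic forcing:\\ The incompressible limit for ill-prepared periodic data}
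\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the low Mach number limit of the non-isentropic Euler system on the two- and three-dimensional torus, for ill-prepared data with entropy variations of order one. The acoustic frequencies then move with the flow. The averaged system proposed by M\'etivier and Schochet has been known only formally, because the flow might be trapped in a resonance or run into a multiple eigenvalue. We prove that an arbitrarily weak non-degenerate random force excludes both. As a consequence, the action of every acoustic mode is conserved in the limit, and every limit point solves the averaged system. For a residual set of data, the whole family converges in probability.
\end{abstract}

\section{Introduction}

At low Mach number, the motion of a gas splits into a slow incompressible flow and fast sound waves. In a periodic box the waves cannot escape, and one has to decide what they do to the slow flow. Breit, Feireisl and Hofmanov\'a \cite{BFH} identified the inviscid incompressible limit of a stochastically forced barotropic fluid on the torus by means of relative energy. Their data are \emph{well-prepared}, meaning that they carry no sound, and they set the \emph{ill-prepared} case aside. For deterministic barotropic fluids this case is well understood, see Schochet \cite{Sch}, Lions and Masmoudi \cite{LM}, and Masmoudi \cite{Mas}. These results rely on the fact that the acoustic operator has constant coefficients.

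A real gas also carries entropy. The speed of sound is then transported by the flow, so the acoustic operator is one of the unknowns. M\'etivier and Schochet \cite{MS1} obtained bounds independent of the Mach number and identified the limit in the whole space, where the waves disperse. In \cite{MS2} they turned to the periodic problem. They proved generic averaging theorems for finite-dimensional models and in one space dimension, and derived the limit equations formally in higher dimensions. Bresch, Desjardins, Grenier and Lin \cite{BDGL} gave a formal derivation for viscous flows, and the sets of double and resonant eigenvalues were studied in \cite{BDG}. See Alazard \cite{Ala} for a survey. To the best of our knowledge, the averaged system has not been justified in any dimension $d\ge2$.

Our goal is to justify it in the presence of a random force, however weak. On $\mathcal T^d=(\R/2\pi\mathbb Z)^d$, $d=2,3$, we consider
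\begin{equation}\label{euler}
\boxed{\begin{aligned}
\dd\vr+\Div(\vr u)\,\dd t&=0,\\
\dd(\vr u)+\big[\Div(\vr u\otimes u)+\ep^{-2}\nabla p\big]\dd t&=\vr\sum_{k\ge1}\sigma_k\,\dd W_k,\\
\dd(\vr S)+\Div(\vr Su)\,\dd t&=0,\qquad p=\vr^\gamma e^S,\quad\gamma>1,
\end{aligned}}
\end{equation}
where $\ep$ is the Mach number, the $W_k$ are independent Brownian motions, and the $\sigma_k$ are smooth solenoidal fields.

Put $b=\gamma e^{S/\gamma}$. Sound waves are described by the operator $\A_b=-\Div(b\nabla\,\cdot\,)$. We write $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ for its eigenvalues, $\vp_j$ for real $L^2$-orthonormal eigenfunctions, and $\omega_j=\sqrt{\lambda_j}$. The \emph{action} $I_j$ of the $j$-th mode is its energy divided by $\omega_j$. The averaged system says that the actions are constant and that the slow velocity $v$ obeys
\begin{equation}\label{lim}
\boxed{\begin{gathered}
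\Div v=0,\qquad \partial_tb+v\cdot\nabla b=0,\\
\dd v+\big[v\cdot\nabla v+b\nabla\Pi\big]\dd t=b\,K(b)\nabla b\,\dd t+\sum_{k\ge1}\sigma_k\,\dd W_k,\qquad
K(b)=\sum_{j\ge1}\frac{I_j}{2\omega_j}\,|\nabla\vp_j|^2 .
\end{gathered}}
\end{equation}
This is the incompressible Euler system with density $\gamma/b$, driven by the radiation force of the sound waves.

The formal derivation of \eqref{lim} breaks down in two situations. The flow may stay on a \emph{resonance} $\omega_j+\omega_k=\omega_l$ for a set of times of positive measure, or it may meet a \emph{crossing} $\lambda_j=\lambda_{j+1}$ at a single instant. In either case the actions may change. There are infinitely many such conditions, so shortening the time interval does not remove them. Moreover, until they are excluded the limit is not known to satisfy any closed equation. We organize the proof as follows.

\begin{itemize}
\item We adapt the estimates of \cite{MS1} to a force that is white in time (Section \ref{UB}). They show that in the limit $b$ is transported by a velocity equal to the noise plus an unknown Lipschitz function of time.
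\item We study the spectrum of $\A_b$ under \emph{volume preserving} deformations of $b$, the only ones available to the limit flow (Section \ref{SP}). If $b$ is not constant, no linear relation between the frequencies persists to infinite order, and crossings have codimension at least two.
\item We deduce that, whatever the unknown part of the velocity may be, the flow almost surely spends zero time in resonance and \emph{never} meets a crossing (Section \ref{ST}).
\item We average along each path (Section \ref{AV}) and complete the proofs in Section \ref{PF}.
\end{itemize}

\begin{Remark}
The idea that noise makes resonant times negligible is used in the averaging theory of Freidlin and Wentzell \cite{FW} and of Kuksin and Piatnitski \cite{KP}. Here the frequencies depend only on $b$, which is not forced, and we use an iteration in the spirit of Norris' lemma \cite{Nor}. That double eigenvalues should have codimension two is the rule of von Neumann and Wigner. The underlying transversality is not automatic, see Colin de Verdi\`ere \cite{CdV} and Teytel \cite{Tey}, and we do not assume it. Analyticity is a familiar tool for generic spectral properties, see for instance \cite{PS}.
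\end{Remark}

\section{Mathematical framework and main results}

Integrals without a domain are taken over $\mathcal T^d$ with respect to the normalized Lebesgue measure. We denote by $\X$ the space of smooth solenoidal fields of zero mean, with the $C^\infty$ topology. We assume
\begin{equation}\label{noise}
\sigma_k\in\X,\qquad\sum_{k}\|\sigma_k\|_{H^s}^2<\infty\ \text{ for all }s,\qquad\operatorname{span}\{\sigma_k\}\text{ is dense in }\X .
\end{equation}
These conditions are preserved if all the $\sigma_k$ are multiplied by a small positive number.

\subsection{Acoustic variables}

Let $\kappa=\gamma-1$ and define $q$ by $p^{\kappa/\gamma}=1+\kappa\ep q$. For smooth solutions, \eqref{euler} is equivalent to
\begin{equation}\label{sys}
\begin{gathered}
\partial_tq+u\cdot\nabla q+(\ep^{-1}+\kappa q)\Div u=0,\qquad\partial_tb+u\cdot\nabla b=0,\\
\partial_t(u-z)+u\cdot\nabla u+\ep^{-1}b\nabla q=0,
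\end{gathered}
\end{equation}
with $z=\sum_k\sigma_kW_k$. Every field $u$ splits uniquely as $u=v+b\nabla\psi$ with $\Div v=0$, and we write $v=\mathcal P_bu$. With $\bar q=\int q$ and $h_j=b\nabla\vp_j/\omega_j$ we have
\begin{equation}\label{exp}
q=\bar q+\sum_{j\ge1}q_j\vp_j,\qquad u=v+\sum_{j\ge1}u_jh_j,\qquad q_j=\int q\vp_j,\quad u_j=\frac1{\omega_j}\int u\cdot\nabla\vp_j .
\end{equation}
If $\lambda_j$ is simple, the energy and the action of the $j$-th mode are
\[
E_j=\tfrac12(q_j^2+u_j^2),\qquad I_j(q,u,b)=E_j/\omega_j .
\]
Otherwise we put $I_j=\infty$. We say that $b$ has \emph{simple spectrum} if all the $\lambda_j$ are simple. Such a function $b$ is not constant.

\subsection{Solutions of the primitive system}

Fix any $R>1$. The initial data belong to the set
\[
\mathcal D=\big\{y=(q_0,u_0,b_0)\in C^\infty:\ \|y\|_{H^3}<R,\ b_0>1/R\big\},
\]
with the $C^\infty$ topology. Neither $\nabla q_0$, $\Div u_0$ nor $\nabla b_0$ is assumed to be small.

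\begin{Proposition}\label{Pub}
There are $T,\ep_0>0$, depending only on $R$ and $\gamma$, with the following property. Let $y\in\mathcal D$, $0<\ep\le\ep_0$ and $z\in C([0,T];\X)$, with $z(0)=0$ and $\sup_t\|z\|_{H^4}\le1$. Then \eqref{sys} has a unique solution with data $y$ and $(q,u-z,b)\in C^1([0,T];C^\infty)$. Its restriction to $[0,t]$ depends continuously on $z|_{[0,t]}$. For every $s\ge3$, with $v=\mathcal P_bu$,
\begin{equation}\label{ub}
\sup_{t\le T}\Big(\|(q,u,b)\|_{H^s}+\|\partial_tb\|_{H^s}+\|\partial_t(v-z)\|_{H^s}\Big)\le C,
\end{equation}
where $C$ depends only on $s,R,\gamma$ and on bounds for $y$ and $z$ in $H^{s+2}$.
\end{Proposition}

We apply this to the stopped noise
\begin{equation}\label{stop}
z(t)=\sum_k\sigma_kW_k(t\wedge\tf),\qquad\tf=T\wedge\inf\Big\{t:\Big\|\sum_k\sigma_kW_k(t)\Big\|_{H^4}\ge1\Big\}.
\end{equation}
The resulting adapted process $(q^\ep,u^\ep,b^\ep)$ solves \eqref{euler} on $[0,\tf]$, and we set $v^\ep=\mathcal P_{b^\ep}u^\ep$. The stopping time $\tf$ is positive and does not depend on $\ep$. It equals $T$ with probability close to one if the noise is weak.

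\subsection{Solutions of the averaged system}

\begin{Definition}\label{Dadm}
Consider a stochastic basis with a complete right-continuous filtration and independent Brownian motions $W_k$ relative to it. Define $z$ and $\tf$ by \eqref{stop}. An adapted process $(v,b)$ with paths in $C([0,T];C^\infty)$ is \emph{admissible} if, almost surely,
\begin{itemize}
\item $\Div v=0$, and $v-z$ is Lipschitz in time with values in every $H^s$;
\item $\partial_tb+v\cdot\nabla b=0$, and $b(0)$ is positive and not constant.
\end{itemize}
It is a \emph{martingale solution} of \eqref{lim} with actions $(I_j)$ if, in addition, almost surely $b(t)$ has simple spectrum for every $t\in[0,\tf]$ and \eqref{lim} holds on $[0,\tf]$ for some $\Pi$.
\end{Definition}

The actions of smooth data decay faster than any power of $j$, so the series defining $K$ converges in $C^\infty$.

\subsection{Main results}

\begin{Theorem}\label{T1}
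Assume \eqref{noise}. Let $y=(q_0,u_0,b_0)\in\mathcal D$, where $b_0$ has simple spectrum, and put $I_j=I_j(y)$. Let $(q^\ep,u^\ep,b^\ep)$ be the solutions with data $y^\ep$, where $y^\ep\to y$ in $\mathcal D$ as $\ep\to0$.
\begin{itemize}
\item[(i)] For every $j\ge1$,
\[
\sup_{t\le\tf}\big|I_j\big(q^\ep(t),u^\ep(t),b^\ep(t)\big)-I_j\big|\to0\quad\text{in probability.}
\]
\item[(ii)] Along any sequence $\ep\to0$, the laws of $(v^\ep,b^\ep)$ are tight on $C([0,T];C^\infty)$. Every limit point is the law of a martingale solution of \eqref{lim} with actions $(I_j)$ and initial data $(\mathcal P_{b_0}u_0,b_0)$.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{T2}
There is a residual set $\mathcal G\subset\mathcal D$ of data with simple spectrum such that, for $y\in\mathcal G$, the whole family $(v^\ep,b^\ep)(\cdot\wedge\tf)$ converges in probability in $C([0,T];C^\infty)$. The limit solves \eqref{lim} on $[0,\tf]$, on the original stochastic basis. The set $\mathcal G$ contains all data with simple spectrum and finitely many non-zero actions.
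\end{Theorem}

\begin{Remark}
Simplicity of the spectrum of $b_0$ is a generic condition, see Section \ref{PF}. Nothing is assumed about resonances at $t=0$. Constant entropy has to be excluded, since $b$ then stays constant and its resonances persist.
\end{Remark}

\begin{Remark}
The radiation force cannot be absorbed in the pressure. Suppose that the number of non-zero actions is finite and positive. Proposition \ref{Pst}(ii), applied to $\sum I_j\omega_j$, shows that almost surely $K\nabla b$ is not a gradient for a.a.\ $t\le\tf$. The limit therefore does not solve the usual inhomogeneous incompressible Euler system.
\end{Remark}

\begin{Remark}
Two questions are not settled here. Our proof needs the noise, so it does not cover the unforced system with generic data. Also, we prove uniqueness for \eqref{lim} only when finitely many actions are non-zero. For data outside $\mathcal G$, the slow variables are only shown to converge along subsequences.
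\end{Remark}

\section{Uniform bounds - proof of Proposition \ref{Pub}}\label{UB}

We follow the method of \cite{MS1}, noting that it requires no time derivative of $z$. Put
\[
w=u-z,\quad U=(q,w),\quad a=1+\kappa\ep q,\quad D=\partial_t+u\cdot\nabla,\quad\LL(f,g)=(a\Div g,\ b\nabla f).
\]
Then
\begin{equation}\label{symm}
DU+\ep^{-1}\LL U=(0,-u\cdot\nabla z),\qquad Db=0,\qquad Da=-\kappa a\Div u .
\end{equation}
For fixed $\ep$, this is a symmetrizable hyperbolic system with coefficients continuous in time. By the classical theory \cite{Kato75} it has a unique local smooth solution, which depends continuously on $z$. The solution continues as long as its $H^3$ norm is bounded and $a$ stays away from zero. The bound $b>1/R$ is preserved. We work on an interval where $\|a-1\|_{H^3}\le\delta_0$, with $\delta_0$ so small that $\frac12\le a\le\frac32$.

\step{1} Let $\LL^kU=(q^{(k)},w^{(k)})$, $N_s=\|(U,b)\|_{H^s}$, and
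\[
\mathcal E_s^2=\sum_{k=0}^s\int\Big(\frac{|q^{(k)}|^2}{a}+\frac{|w^{(k)}|^2}{b}\Big)+\|\curl(w/b)\|_{H^{s-1}}^2+\|b\|_{H^s}^2 .
\]
We claim that, for $s\ge3$,
\begin{equation}\label{en}
\frac{\dd}{\dd t}\mathcal E_s\le C\big(s,N_3,\|z\|_{H^{s+1}}\big)(1+N_s).
\end{equation}
Indeed,
\[
(D+\ep^{-1}\LL)\LL^kU=[D,\LL^k]U+\LL^k(0,-u\cdot\nabla z).
\]
The operator $\LL$ is skew-symmetric for the weights $(1/a,1/b)$, so the singular term drops out of the energy identity. The derivative $D$ of each weight is bounded by \eqref{symm}. Also by \eqref{symm}, $[D,\LL]$ is a first order operator with coefficients linear in $a\nabla u$ and $b\nabla u$. Hence $[D,\LL^k]U$ is a sum of products containing $k+1$ derivatives in total, shared among at least two factors. Moser's inequalities bound it in $L^2$ by the right-hand side of \eqref{en}.

Next, $D(w/b)+\ep^{-1}\nabla q=-b^{-1}u\cdot\nabla z$, so $\curl(w/b)$ solves a transport equation without a singular term. The usual transport estimates for this quantity and for $b$ complete the proof of \eqref{en}.

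\step{2} For $V=(f,g)$ and $1\le m\le s$, the div--curl estimate gives
\begin{equation}\label{ell}
\|V\|_{H^m}\le C\big(\|a\|_{H^s},\|b\|_{H^s}\big)\Big(\|\LL V\|_{H^{m-1}}+\|\curl(g/b)\|_{H^{m-1}}+\|V\|_{L^2}\Big).
\end{equation}
For $k\ge1$ we have $\curl(w^{(k)}/b)=0$. Applying \eqref{ell} with $s=3$ to $\LL^2U$, $\LL U$ and $U$ in turn, we bound $N_3$ by an increasing function of $\mathcal E_3$. Thus \eqref{en} bounds $N_3$ on an interval $[0,T]$ independent of $\ep$. Since $\|a-1\|_{H^3}\le\kappa\ep N_3<\delta_0$ for small $\ep$, the solution exists on $[0,T]$.

\step{3} Suppose that $N_s$ is bounded on $[0,T]$. By \eqref{ell}, $\|\LL U\|_{H^s}\le C\mathcal E_{s+1}$. One more div--curl estimate, in which $\|b\|_{H^{s+1}}$ enters linearly, gives $N_{s+1}\le C(1+\mathcal E_{s+1})$. Now \eqref{en} and Gronwall's lemma bound $N_{s+1}$ on the same interval.

Finally, $\partial_tb=-u\cdot\nabla b$ is bounded. As $\mathcal P_bz=z$ and $\mathcal P_b(b\nabla q)=0$, we have
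\[
\partial_t(v-z)=-\mathcal P_b(u\cdot\nabla u)+(\partial_t\mathcal P_b)w,
\]
which is bounded by elliptic regularity. This proves \eqref{ub}. \qed

\section{The acoustic spectrum under volume preserving deformations}\label{SP}

A \emph{smooth functional} is a $C^\infty$ map defined on an open set of positive functions in some $H^s$, $s\ge3$. Its derivative along a smooth field $\xi$ with flow $\Phi_\xi^\tau$ is
\[
\partial_\xi f(b)=Df(b)[\xi\cdot\nabla b]=\frac{\dd}{\dd\tau}f(b\circ\Phi^\tau_\xi)\Big|_{\tau=0}.
\]
This is again a smooth functional, on $H^{s+1}$. All functionals will be evaluated at smooth functions $b$.

We use some standard perturbation theory \cite{Kato}. If a finite group of eigenvalues is separated from the rest of the spectrum, its spectral subspace has, locally in $b$, an orthonormal basis $(\vp_i)$ depending smoothly on $b$. The dependence is smooth both from $L^\infty$ to $H^1$ and from $H^s$ to $H^{s+1}$. Such a basis is obtained by applying the Riesz projection and the Gram--Schmidt procedure to a fixed basis. Then
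\[
\A_b\vp_i=\sum_lM_{il}\vp_l,\qquad M_{il}=\int b\nabla\vp_i\cdot\nabla\vp_l .
\]
At a point $b$ where $M$ is a multiple of the identity, in particular for a simple eigenvalue,
\begin{equation}\label{first}
\partial_\xi M_{il}=\int(\xi\cdot\nabla b)\,\nabla\vp_i\cdot\nabla\vp_l .
\end{equation}
An eigenfunction $\vp$ with eigenvalue $\lambda>0$ satisfies
\begin{equation}\label{stress}
\Div(b\nabla\vp\otimes\nabla\vp)=\tfrac b2\nabla|\nabla\vp|^2-\tfrac\lambda2\nabla\vp^2,\qquad\Div(b\nabla\vp^2)=2b|\nabla\vp|^2-2\lambda\vp^2 .
\end{equation}
Moreover, $\nabla\vp$ cannot vanish on a non-empty open set. Otherwise $\vp$ would vanish there too, contrary to unique continuation \cite{Aro}. We write $O_b=\{x:\nabla b(x)\ne0\}$.

\subsection{Rapidly oscillating deformations}

Take finitely many basis functions $\vp_i$ as above. Let $c_{il}=c_{li}$ be constants or smooth functions of simple eigenvalues, and put
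\begin{equation}\label{tens}
\T=\sum c_{il}\nabla\vp_i\otimes\nabla\vp_l,\qquad P=\sum c_{il}\vp_i\vp_l,\qquad\RR=\nabla(\tr\T)\wedge\nabla b .
\end{equation}
For $k\in\mathbb Z^d\setminus\{0\}$, $e\perp k$ and $N\in\mathbb N$, let
\[
\xi_N=e\cos(Nk\cdot x)\in\X,\qquad n=k/|k|,\qquad g_N=-N|k|(e\cdot\nabla b)\sin(Nk\cdot x).
\]

\begin{Lemma}\label{Losc}
Write $\delta=\partial_{\xi_N}$. Up to terms bounded in $L^2$ as $N\to\infty$,
\begin{gather*}
\nabla\delta b=g_Nn,\qquad\nabla\delta P=0,\qquad\nabla\delta\T=-\frac{g_N}{b}\,n\otimes(n\otimes\T n+\T n\otimes n),\\
\delta\RR=-g_N\,n\wedge\Big(\frac2b(n\cdot\T n)\nabla b+\nabla\tr\T\Big).
\end{gather*}
\end{Lemma}

\begin{proof}
The function $\delta b=(e\cdot\nabla b)\cos(Nk\cdot x)$ is bounded in $L^\infty$, and its gradient is as stated. Hence $\delta M$ and $\delta c_{il}$ are bounded, and $\delta\vp_i$ is bounded in $H^1$. Differentiating the equation for $\vp_i$, we get $\A_b\delta\vp_i=g_N\,n\cdot\nabla\vp_i+O_{L^2}(1)$. The function
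\[
\theta_N=-\frac{(e\cdot\nabla b)(n\cdot\nabla\vp_i)}{N|k|\,b}\sin(Nk\cdot x)
\]
satisfies the same relation, so $\delta\vp_i-\theta_N$ is bounded in $H^2$. Therefore
\[
\nabla^2\delta\vp_i=-\frac{g_N}b(n\cdot\nabla\vp_i)\,n\otimes n+O_{L^2}(1),
\]
and the formulas follow from the product rule.
\end{proof}

We combine the lemma with the following observation. Let $h(x,n)$ be bounded and continuous, and suppose that $N^{-1}g_Nh(\cdot,n)\to0$ in $L^2(O_b)$ for all $k$ and $e$. Then
\begin{equation}\label{princ}
h(x,n)=0\quad\text{for all }x\in O_b\text{ and all unit vectors }n .
\end{equation}
Indeed, we first get $(e\cdot\nabla b)h=0$ on $O_b$. If $k$ is not parallel to $\nabla b(x)$, we may choose $e$ with $e\cdot\nabla b(x)\neq0$. Such directions are dense, because $d\ge2$.

\begin{Lemma}\label{Lrank}
Suppose that $\RR(b)=0$ and that the linear map $\X\ni\xi\mapsto\partial_\xi\RR(b)$ has finite rank. Then $\T(x)$ is a multiple of the identity at every $x\in O_b$.
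\end{Lemma}

\begin{proof}
By Lemma \ref{Losc}, $N^{-1}\delta\RR\to0$ weakly in $L^2$. The sequence lies in a finite-dimensional space, so it converges strongly. Since $\RR=0$, we have $\nabla\tr\T=\mu\nabla b$ on $O_b$ for some function $\mu$. Now \eqref{princ} gives
\[
\big(2b^{-1}n\cdot\T n+\mu\big)\,n\wedge\nabla b=0\quad\text{on }O_b .
\]
Hence $n\cdot\T n$ does not depend on $n$.
\end{proof}

\subsection{Resonances}

\begin{Proposition}\label{Pres}
Let $f=\sum_ic_i\omega_i$ be a finite sum over distinct indices $i\ge1$, with real coefficients $c_i\ne0$. Let $b>0$ be smooth and not constant, and let the eigenvalues $\lambda_i(b)$ occurring in $f$ be simple. Then there are $r\ge1$ and $\xi_1,\dots,\xi_r\in\X$ such that $\partial_{\xi_1}\cdots\partial_{\xi_r}f(b)\ne0$.
\end{Proposition}

\begin{proof}
Let $\mathcal S$ be the set of functions $b$ that satisfy the hypotheses but not the conclusion.

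\step{1} We show that if $b\in\mathcal S$ and $\xi\in\X$ is a trigonometric polynomial, then $b\circ\Phi_\xi^\tau\in\mathcal S$ for small $\tau$.

Choose $\tau_0$ so that the relevant eigenvalues stay simple for $|\tau|\le\tau_0$. For trigonometric polynomials $\xi_1,\dots,\xi_r\in\X$, put $\Psi=\Phi_\xi^\tau\circ\Phi_{\xi_1}^{\tau_1}\circ\dots\circ\Phi_{\xi_r}^{\tau_r}$. Since $\Psi$ preserves volume, $\A_{b\circ\Psi}$ is unitarily equivalent to the operator associated with the form
\[
\int b\,\big|(D\Psi\circ\Psi^{-1})^{\top}\nabla\vp\big|^2 .
\]
The coefficients of this form are real analytic in $(\tau,\tau_1,\dots,\tau_r)$ with values in $L^\infty$. Hence $f(b\circ\Psi)$ is analytic near $[-\tau_0,\tau_0]\times\{0\}$. Its derivatives at the origin are iterated derivatives of $f$ at $b$, so they vanish, and $f(b\circ\Psi)$ is constant. The claim follows because trigonometric polynomials are dense in $\X$.

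Consequently, an identity that holds on $O_b$ for \emph{every} $b\in\mathcal S$ may be differentiated along the fields $\xi_N$.

\step{2} For $m\ge0$, put
\[
\T_m=\sum_ic_i\omega_i^{2m-1}\nabla\vp_i\otimes\nabla\vp_i,\qquad P_m=\sum_ic_i\omega_i^{2m-1}\vp_i^2 .
\]
By \eqref{first}, every $b\in\mathcal S$ satisfies $0=2\partial_\xi f=\int\tr\T_0\ \xi\cdot\nabla b$ for all $\xi\in\X$. Hence $\nabla\tr\T_0\wedge\nabla b=0$. By Step 1 and density, the derivatives of this expression along $\X$ vanish too. Lemma \ref{Lrank} shows that $\T_0$ is a multiple of the identity on $O_b$.

\step{3} Suppose that $\T_m=\mu\,\mathbb I$ on $O_b$ for every $b\in\mathcal S$, where $\mu=d^{-1}\tr\T_m$. We apply $\nabla\delta$ to the identity $\T_m-d^{-1}(\tr\T_m)\mathbb I=0$. Lemma \ref{Losc} and \eqref{princ} give $\mu\,(n\otimes n-d^{-1}\mathbb I)=0$. Thus $\T_m=0$ on $O_b$.

The first identity in \eqref{stress} now yields $\nabla P_{m+1}=0$ on $O_b$. The second one then yields
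\[
b\tr\T_{m+1}-P_{m+2}=0\quad\text{on }O_b .
\]
Applying $\nabla\delta$ to this identity, we find $\tr\T_{m+1}=2\,n\cdot\T_{m+1}n$ for every unit vector $n$. So $\T_{m+1}$ is again a multiple of the identity on $O_b$.

\step{4} By induction, every $b\in\mathcal S$ satisfies
\[
\sum_ic_i\omega_i^{-1}\lambda_i^m|\nabla\vp_i|^2=0\quad\text{on }O_b,\ \text{ for all }m\ge0 .
\]
The $\lambda_i$ are distinct, so Vandermonde's determinant gives $\nabla\vp_i=0$ on the non-empty open set $O_b$. This is impossible. Hence $\mathcal S$ is empty.
\end{proof}

\subsection{Crossings}

We call $b$ a \emph{regular zero} of a smooth functional $F$ with values in $\R^2$ if $F(b)=0$ and the vectors $\partial_{\sigma_k}F(b)$, $k\ge1$, span $\R^2$.

\begin{Proposition}\label{Pcr}
There is a countable family of smooth $\R^2$-valued functionals with the following property. Every smooth non-constant $b>0$ whose spectrum is not simple is a regular zero of one of them.
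\end{Proposition}

\begin{proof}
Fix $j\ge1$ and $m\ge2$, and consider the set $\mathcal Z$ of smooth non-constant $b>0$ with
\[
\lambda_{j-1}<\lambda_j=\dots=\lambda_{j+m-1}<\lambda_{j+m}.
\]
By separability, $\mathcal Z$ is covered by countably many open subsets of $H^3$ on which this group has a smooth orthonormal basis. We work in one of them and call the first two basis functions $\vp_1,\vp_2$. Put
\[
G=(2M_{12},\,M_{11}-M_{22}),\qquad K_1=2\nabla\vp_1\cdot\nabla\vp_2,\qquad K_2=|\nabla\vp_1|^2-|\nabla\vp_2|^2,
\]
and $\RR_i=\nabla K_i\wedge\nabla b$. If $b\in\mathcal Z$, then $G(b)=0$, and \eqref{first} gives
\[
\partial_\xi G(b)=\int(K_1,K_2)\,\xi\cdot\nabla b .
\]
If this map has rank two on $\X$, then $b$ is a regular zero of $G$, by \eqref{noise}. Otherwise $\RR_1(b)$ and $\RR_2(b)$ are linearly dependent, which we assume from now on.

\step{1} Let $\alpha\in\R^2\setminus\{0\}$ satisfy $\alpha_1\RR_1(b)+\alpha_2\RR_2(b)=0$. We claim that the map $\xi\mapsto\partial_\xi(\alpha_1\RR_1+\alpha_2\RR_2)(b)$ has infinite rank.

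After a constant rotation of $(\vp_1,\vp_2)$ we may assume that $\alpha=(1,0)$. Then $\RR_1$ is of the form \eqref{tens}, with
\[
\T=\nabla\vp_1\otimes\nabla\vp_2+\nabla\vp_2\otimes\nabla\vp_1 .
\]
If the rank were finite, Lemma \ref{Lrank} would make $\T$ a multiple of the identity on $O_b$. But $n\cdot\T n=0$ for $n\perp\nabla\vp_1$, so $\T=0$ there. Hence $|\nabla\vp_1||\nabla\vp_2|=0$ on $O_b$. One of the two gradients then vanishes on a non-empty open set, which is impossible.

\step{2} Fix a countable dense subset of $\mathcal T^d$. By an \emph{evaluation} we mean the value of one component of a tensor field at one of these points.

If $\RR_1(b)=\RR_2(b)=0$, put $\mathcal H=\RR_1$. Otherwise choose an evaluation $\ell$ such that $(\ell\RR_1,\ell\RR_2)\neq0$ at $b$, and define the functional
\[
\mathcal H=(\ell\RR_2)\RR_1-(\ell\RR_1)\RR_2 .
\]
In both cases $\mathcal H(b)=0$. The map $\xi\mapsto\partial_\xi\mathcal H(b)$ differs from a map of the type considered in Step 1 by a map of rank at most two, so it has infinite rank. There are thus evaluations $\ell_1,\ell_2$ such that $F=(\ell_1\mathcal H,\ell_2\mathcal H)$ has a derivative of rank two on $\X$. By \eqref{noise}, $b$ is a regular zero of $F$. Only countably many functionals arise in this way.
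\end{proof}

\section{Absence of resonances and crossings}\label{ST}

The following result makes no use of a momentum equation.

\begin{Proposition}\label{Pst}
Let $(v,b)$ be an admissible process.
\begin{itemize}
\item[(i)] Almost surely, $b(t)$ has simple spectrum for every $t\in(0,\tf]$.
\item[(ii)] Let $f=\sum c_i\omega_i$ be as in Proposition \ref{Pres}. Almost surely, for a.a.\ $t\le\tf$, we have $f(b(t))\ne0$ and $\partial_{\sigma_k}f(b(t))\ne0$ for some $k$.
\end{itemize}
\end{Proposition}

We first show that an integrated planar diffusion misses points.

\begin{Lemma}\label{Lpolar}
Let $X,Y$ be adapted $\R^2$-valued processes on $[0,\infty)$ with
\[
\dd X=Y\dd t,\qquad\dd Y=\beta\,\dd t+\Sigma\,\dd W .
\]
Here $\beta$ is progressively measurable and bounded. The process $\Sigma$ takes values in the Hilbert--Schmidt operators from $\ell^2$ to $\R^2$, and is adapted, bounded and uniformly Lipschitz in time. Assume that $\Sigma\Sigma^\top\ge c_0\mathbb I$ with $c_0>0$. Then, almost surely, $X(t)\neq0$ for all $t>0$.
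\end{Lemma}

\begin{proof}
The matrix $A=(\Sigma\Sigma^\top)^{-1/2}$ is Lipschitz in time. By L\'evy's characterization, $AY$ is a planar Brownian motion plus the locally bounded drift $\int(\dot AY+A\beta)\,\dd t$. Planar Brownian motion does not hit points. By stopping and Girsanov's theorem, almost surely $Y(t)\ne0$ for all $t>0$.

Hence, near any zero of $X$ at a positive time, one component of $Y$ stays away from zero. We restart at a rational time and, if necessary, change signs and exchange coordinates. It then suffices to treat the following situation, for a constant $c>0$. We have $X_1(0)<0$, $Y_1(0)>c$ and $|Y(0)|<1/c$. Let $\rho$ be the first time at which $Y_1=c$ or $|Y|=1/c$, and let $\tau$ be the first zero of $X_1$. We must show that the event
\[
\Gamma=\{\tau<\rho,\ X(\tau)=0\}
\]
has probability zero.

Let $\tau_n=\rho\wedge\inf\{t:X_1(t)\ge-1/n\}$, and let $e_n$ be a measurably chosen unit vector orthogonal to $Y(\tau_n)$. Put
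\[
h_n=\frac1{nY_1(\tau_n)}\in\Big[\frac cn,\frac1{cn}\Big].
\]
On $\Gamma$ we have $n(\tau-\tau_n-h_n)\to0$, by continuity of $Y$, and
\begin{equation}\label{hit}
0=e_n\cdot X(\tau_n)+\int_0^{\tau-\tau_n}e_n\cdot\big(Y(\tau_n+s)-Y(\tau_n)\big)\,\dd s .
\end{equation}
By the assumptions on $\beta$ and $\Sigma$, and by Doob's inequality,
\[
\sqrt n\sup_{s\le1/(cn)}\Big|Y(\tau_n+s)-Y(\tau_n)-\Sigma(\tau_n)\big(W(\tau_n+s)-W(\tau_n)\big)\Big|\to0
\]
in probability. Multiplying \eqref{hit} by $n^{3/2}$, we deduce that $n^{3/2}e_n\cdot X(\tau_n)+\zeta_n\to0$ in probability on $\Gamma$, where
\[
\zeta_n=n^{3/2}\int_0^{h_n}e_n\cdot\Sigma(\tau_n)\big(W(\tau_n+s)-W(\tau_n)\big)\,\dd s .
\]
Conditionally on $\mathfrak F_{\tau_n}$, the number $e_n\cdot X(\tau_n)$ is fixed, and $\zeta_n$ is Gaussian with variance at least $c_0c^3/3$. Therefore $\mathbb P(\Gamma)\le C\eta+o(1)$ for every $\eta>0$, so $\mathbb P(\Gamma)=0$.
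\end{proof}

\begin{proof}[Proof of Proposition \ref{Pst}]
Since $b(t)$ is a rearrangement of $b(0)$, it is positive and not constant.

Let $F$ be a smooth functional. While $b(t)$ lies in its domain, the process $X=F(b)$ has derivative $Y=-\partial_vF(b)$. The linear map $\xi\mapsto\partial_\xi F(b(t))$ is $C^1$ in time, and $v-z$ is Lipschitz. Thus, for $t\le\tf$,
\begin{equation}\label{ito}
\dd X=Y\,\dd t,\qquad\dd Y=\beta\,\dd t-\sum_k\partial_{\sigma_k}F(b)\,\dd W_k .
\end{equation}
Here $\beta$ is locally bounded, and the sequence $(\partial_{\sigma_k}F(b))_k$ is locally Lipschitz in time with values in $\ell^2$. More precisely, we start \eqref{ito} at a rational time. We stop it at $\tf$, or earlier if $b$ comes within distance $1/n$ of the complement of the domain or one of these bounds exceeds $n$. Countably many such intervals cover all $t\in(0,\tf]$ at which $F(b(t))$ is defined.

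\step{1} Let $F$ belong to the family of Proposition \ref{Pcr}. We also stop when the least eigenvalue of $\sum_k\partial_{\sigma_k}F\otimes\partial_{\sigma_k}F$ falls to $1/n$. After the stopping time we continue $(X,Y)$ with zero drift and frozen diffusion coefficient. Lemma \ref{Lpolar} shows that, almost surely, $b(t)$ is not a regular zero of $F$ for any $t\in(0,\tf]$. As the family is countable, (i) follows.

\step{2} Let $F$ be real-valued. As $X$ is $C^1$, we have $Y=0$ at almost every point of $\{X=0\}$. The occupation times formula \cite[Chapter VI]{RY} gives
\[
\int\mathbf 1_{\{Y=0\}}\sum_k|\partial_{\sigma_k}F(b)|^2\,\dd t=0 .
\]
Hence, almost surely and for a.a.\ $t\le\tf$,
\[
F(b(t))=0\quad\Longrightarrow\quad\partial_{\sigma_k}F(b(t))=0\ \text{ for all }k .
\]
We apply this to $f$ and to the countably many functionals $\partial_{\sigma_{k_1}}\cdots\partial_{\sigma_{k_r}}f$, which are defined at $b(t)$ by (i). At almost every time at which one of the two assertions in (ii) fails, all these iterated derivatives vanish. By \eqref{noise}, so do all iterated derivatives along $\X$. Proposition \ref{Pres} excludes this.
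\end{proof}

\section{Averaging}\label{AV}

This section is deterministic.

\begin{Proposition}\label{Pav}
Let $\ep_n\to0$, $y_n\to y$ in $\mathcal D$, and $z_n\to z$ in $C([0,T];\X)$, with $z_n$ as in Proposition \ref{Pub}. Suppose that the corresponding solutions satisfy $(v^n,b^n)\to(v,b)$ in $C([0,T];C^\infty)$.
\begin{itemize}
\item[(i)] The function $v-z$ is Lipschitz in time with values in every $H^s$, and $\partial_tb+v\cdot\nabla b=0$.
\item[(ii)] Suppose that $b(t)$ has simple spectrum for all $t\in[0,t_*]$, and that $\omega_j+\omega_k\ne\omega_l$ for all $j,k,l\ge1$ and a.a.\ $t\in[0,t_*]$. Then $I_j(q^n,u^n,b^n)\to I_j(y)$ uniformly on $[0,t_*]$ for every $j$. Moreover, \eqref{lim} holds on $[0,t_*]$, with actions $I_j(y)$ and with $\dd z$ as the driving term.
\end{itemize}
\end{Proposition}

\begin{proof}
The Lipschitz bound follows from \eqref{ub}. The first equation in \eqref{sys} shows that $\Div u^n\to0$ in distributions. Any weak-$*$ limit $\bar u$ of $u^n$ is therefore solenoidal, and $(\bar u-v)/b$ is a gradient. Hence $\bar u=v$, and (i) follows.

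In the proof of (ii) we omit the index $n$ where no confusion can arise.

\step{1} Fix $j$. For large $n$, the eigenvalue $\lambda_j(b^n)$ is simple on a fixed neighbourhood of $[0,t_*]$ in $[0,T]$. We may choose $\vp_j$ to be $C^1$ in time and uniformly convergent as $n\to\infty$. The derivatives $\dot\vp_j$ and $\dot\omega_j$ are bounded linear functions of $u$, through $\partial_tb=-u\cdot\nabla b$. Since $z$ is solenoidal, it does not contribute to $u_j$. From \eqref{sys} and \eqref{exp} we obtain
\begin{equation}\label{modes}
\begin{aligned}
\dot q_j&=\frac{\omega_j}\ep u_j-\int(u\cdot\nabla q+\kappa q\Div u)\vp_j+\int q\dot\vp_j,\\
\dot u_j&=-\frac{\omega_j}\ep q_j-\frac1{\omega_j}\int(u\cdot\nabla u)\cdot\nabla\vp_j+\frac1{\omega_j}\int u\cdot\nabla\dot\vp_j-\frac{\dot\omega_j}{\omega_j}u_j .
\end{aligned}
\end{equation}
Thus $Z_j=q_j+iu_j$ satisfies $\dot Z_j=-i\ep^{-1}\omega_jZ_j+O(1)$, and $E_j=\frac12|Z_j|^2$ is Lipschitz uniformly in $n$. So is $\bar q$. Passing to a subsequence, we may assume that $\bar q$ and all the $E_j$ converge uniformly.

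Let $\mathcal M$ be a product of one, two or three factors $Z_j$ or $\overline{Z_j}$, with arbitrary indices. Then
\[
\ep\dot{\mathcal M}=-i\Omega^n\mathcal M+O(\ep),
\]
where $\Omega^n$ converges uniformly to the corresponding signed sum $\Omega$ of frequencies of $b$. Any weak-$*$ limit of $\mathcal M$ in $L^\infty(0,t_*)$ therefore vanishes almost everywhere on $\{\Omega\neq0\}$. By our assumptions,
\begin{equation}\label{mono}
\mathcal M\overset{*}{\rightharpoonup}0\quad\text{unless }\mathcal M=|Z_j|^2\text{ for some }j .
\end{equation}
In particular, $q_j^2-E_j$, $u_j^2-E_j$ and $q_ju_j$ tend to zero weakly-$*$.

The norms $\|(1+\A_{b^n})^{s/2}\cdot\|_{L^2}$ are equivalent to the $H^s$ norms, uniformly in $n$ and $t$. By \eqref{ub}, the tails of the series \eqref{exp} are thus uniformly small in $H^2$. To find the weak limit of a quadratic or cubic expression continuous on $H^2$, we may therefore truncate these series, apply \eqref{mono}, and then remove the truncation.

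\step{2} By \eqref{modes}, $\dot E_j=q_j\dot q_j+u_j\dot u_j$ is a cubic form in $(q,u)$, and each of its terms contains $q_j$ or $u_j$ as a factor. By \eqref{mono}, only terms consisting of $q_j^2$ or $u_j^2$ and one slow factor, $v$ or $\bar q$, survive in the limit.

Dots now denote variations along $-v\cdot\nabla b$. The coefficient of $q_j^2$ is
\[
-\int(v\cdot\nabla\vp_j)\vp_j+\int\vp_j\dot\vp_j=0 .
\]
Since $v$ is orthogonal to gradients, the coefficient of $u_j^2$ is
\[
-\frac1{\omega_j}\int(v\cdot\nabla h_j+h_j\cdot\nabla v)\cdot\nabla\vp_j+\frac1{\omega_j}\int h_j\cdot\nabla\dot\vp_j-\frac{\dot\omega_j}{\omega_j}.
\]
Here $\int h_j\cdot\nabla\dot\vp_j=\omega_j\int\vp_j\dot\vp_j=0$. Integrating by parts and using \eqref{stress} and \eqref{first}, we find
\[
\int(v\cdot\nabla h_j)\cdot\nabla\vp_j=\int(h_j\cdot\nabla v)\cdot\nabla\vp_j=\frac1{2\omega_j}\int(v\cdot\nabla b)|\nabla\vp_j|^2=-\dot\omega_j .
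\]
The coefficient of $u_j^2$ is thus $\dot\omega_j/\omega_j$. In the limit $\dot E_j=(\dot\omega_j/\omega_j)E_j$, so $E_j=I_j(y)\,\omega_j$. This limit does not depend on the subsequence.

\step{3} Let $\zeta$ be a smooth solenoidal field. Since $(u-v)/b$ is a gradient, \eqref{sys} gives
\[
\frac{\dd}{\dd t}\int\frac{(v-z)\cdot\zeta}{b}=-\int\Big[u\cdot\nabla\Big(\frac ub\Big)-z\,\Big(u\cdot\nabla\frac1b\Big)\Big]\cdot\zeta .
\]
By \eqref{mono}, the limit of the right-hand side is the same expression with $v$ in place of $u$, and with the following term added in the bracket:
\[
\sum_jE_j\,h_j\cdot\nabla\Big(\frac{h_j}b\Big)=\sum_j\frac{E_j}{2\lambda_j}\,b\nabla|\nabla\vp_j|^2=b\nabla K .
\]
Using the transport equation for $b$ and the identity $b\nabla K=\nabla(bK)-K\nabla b$, we conclude that
\begin{equation}\label{limp}
b^{-1}\big(\partial_t(v-z)+v\cdot\nabla v\big)+\nabla\Pi=K\nabla b
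\end{equation}
for some $\Pi$. This is \eqref{lim}.
\end{proof}

\section{The incompressible limit}\label{PF}

\subsection{Proof of Theorem \ref{T1}}

Let $\ep_n\to0$. By \eqref{ub} and the Arzel\`a--Ascoli theorem, the laws of $(v^{\ep_n},b^{\ep_n},W,z,\tf)$ are tight. Here $W$ is regarded as an element of $C([0,T];\R^{\mathbb N})$. By Skorokhod's theorem, a subsequence has copies $(v^n,b^n,W^n,z^n,\tf^n)$ on another probability space that converge almost surely to a limit $(v,b,W,z,\tf)$.

The law of the last three components does not depend on $n$, so \eqref{stop} holds for the limit. The increments of $W^n$ after time $t$ are independent of $(v^n,b^n,W^n)|_{[0,t]}$, and this property passes to the limit. Hence the $W_k$ are independent Brownian motions relative to the augmented filtration generated by $(v,b,W)$. By equality of laws, $(v^n,b^n)$ comes from the solution of \eqref{sys} driven by $z^n$. Proposition \ref{Pav}(i) now shows that $(v,b)$ is admissible.

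The spectrum of $b(0)=b_0$ is simple by assumption. Together with Proposition \ref{Pst}, this shows that the hypotheses of Proposition \ref{Pav}(ii) hold almost surely with $t_*=\tf$. This proves (ii), and also the almost sure uniform convergence of the actions on $[0,\tf]$.

Finally, $\tf^n\to\tf$, and each action is Lipschitz near $\tf$ uniformly in $n$, by Step 1 of the previous proof. We may therefore replace $\tf$ by $\tf^n$. Since the original sequence was arbitrary, (i) follows. \qed

\subsection{Proof of Theorem \ref{T2}}

\step{1} Suppose that only finitely many actions are non-zero. We prove pathwise uniqueness for \eqref{lim}. Let $(v,b)$ and $(v',b')$ be solutions with the same data, actions and noise. It suffices to show that they agree for a short time after any instant $t_0<\tf$ up to which they agree.

Near $t_0$, the normalized eigenfunctions corresponding to a given index can be chosen so that $\int\vp_j\vp_j'\ge\frac12$. They satisfy
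\[
(\A_b-\lambda_j)\vp_j'=(\lambda_j'-\lambda_j)\vp_j'-\Div\big((b-b')\nabla\vp_j'\big).
\]
We test this with $\vp_j$, and then invert $\A_b-\lambda_j$ on the orthogonal complement of $\vp_j$. As $\lambda_j$ is simple and $\nabla\vp_j'$ is bounded, we get
\[
|\lambda_j-\lambda_j'|+\|\vp_j-\vp_j'\|_{H^1}\le C\|b-b'\|_{L^2}.
\]
Hence $\|K-K'\|_{L^2}\le C\|b-b'\|_{L^2}$.

Up to a gradient, $K\nabla b-K'\nabla b'$ equals $(K-K')\nabla b-(b-b')\nabla K'$. We subtract the two equations \eqref{limp} and test with $v-v'$. We also subtract the transport equations and test with $b-b'$. Since $\partial_t(v'-z)$ is bounded, we obtain
\[
\frac{\dd}{\dd t}\int\Big(\frac{|v-v'|^2}b+|b-b'|^2\Big)\le C\int\Big(\frac{|v-v'|^2}b+|b-b'|^2\Big).
\]
Uniqueness follows from Gronwall's lemma.

\step{2} Let $V^\ep(y)$ be the stopped process $(v^\ep,b^\ep)(\cdot\wedge\tf)$ with data $y$. Let $\operatorname{dist}$ be a bounded complete metric on $C([0,T];C^\infty)$, and put
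\[
\Delta(y)=\limsup_{y',y''\to y,\ \ \ep',\ep''\to0}\mathbb E\big[\operatorname{dist}\big(V^{\ep'}(y'),V^{\ep''}(y'')\big)\big].
\]
This function is upper semicontinuous on $\mathcal D$, so $\{\Delta=0\}$ is a $G_\delta$ set.

Suppose that $y$ has simple spectrum and finitely many non-zero actions. Following Gy\"ongy and Krylov \cite{GK}, we repeat the proof of Theorem \ref{T1} for pairs of solutions driven by the same noise. Every joint limit consists of two solutions of \eqref{lim} with the same data, actions and noise. They coincide on $[0,\tf]$ by Step 1. Hence $\Delta(y)=0$.

\step{3} The regular zeros of a smooth functional $F$ form a nowhere dense set. Indeed, they are relatively closed in the open set where the vectors $\partial_{\sigma_k}F$ span $\R^2$, and a suitable flow $\Phi^\tau_{\sigma_k}$ moves any of them off $\{F=0\}$. By Proposition \ref{Pcr}, the data with simple spectrum are therefore residual in the Baire space $\mathcal D$.

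Truncating the series \eqref{exp}, we see that the data considered in Step 2 are dense. Consequently,
\[
\mathcal G=\{\Delta=0\}\cap\{b_0\text{ has simple spectrum}\}
\]
is residual and contains those data. For $y\in\mathcal G$ and $y^\ep\to y$, the family $V^\ep(y^\ep)$ is Cauchy in probability. Its limit is adapted, and the proof of Theorem \ref{T1} shows that it solves \eqref{lim} on $[0,\tf]$. \qed

\end{document}
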